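\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\title[The Lieb--Thirring constant in 2D]{On the optimal Lieb--Thirring constant in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the best constant $L_\gamma$ in the Lieb--Thirring inequality for the $\gamma$-th moment of the negative eigenvalues of a Schr\"odinger operator in the plane. Lieb and Thirring conjectured that, for small $\gamma>0$, it equals the constant for a single bound state, which is given by a Gagliardo--Nirenberg inequality. We prove that the ratio of the two constants tends to $1$ as $\gamma\to0$, and that $L_\gamma\sim(4\pi e\gamma)^{-1}$. At the endpoint $\gamma=0$ we prove a logarithmic inequality and find all admissible values of its leading constant.
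\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $V\geq0$ be a potential on $\R^2$, and let $-E_1\leq-E_2\leq\dots$ be the negative eigenvalues of $-\Delta-V$. The Lieb--Thirring inequality~\cite{LieThi-76} states that
\begin{equation}\label{eq:LT}
\sum_j E_j^\gamma\leq L_\gamma\int_{\R^2}V^{1+\gamma}
\end{equation}
for every $\gamma>0$. Throughout, $L_\gamma$ denotes the smallest possible constant. Finding this constant, and its analogues in other dimensions, is a long-standing problem of spectral theory. See~\cite{FraLapWei-22} for its history and applications.

Keeping only the first term of the sum defines a constant $L^{(1)}_\gamma\leq L_\gamma$, namely
\begin{equation}\label{eq:L1}
L^{(1)}_\gamma:=\sup_V\frac{E_1^\gamma}{\int_{\R^2}V^{1+\gamma}}=\frac{\gamma^\gamma}{(1+\gamma)^{1+\gamma}}\,C_\gamma^{\,\gamma}.
\end{equation}
Here $C_\gamma$ is the best constant in the Gagliardo--Nirenberg inequality
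$$
\int_{\R^2}|u|^{2+2/\gamma}\leq C_\gamma\left(\int_{\R^2}|\nabla u|^2\right)^{1/\gamma}\int_{\R^2}|u|^2.
$$
Weyl's law gives a second lower bound, $L_\gamma\geq L_\gamma^{\rm cl}=(4\pi(1+\gamma))^{-1}$. It was conjectured in~\cite{LieThi-76} that $L_\gamma$ is the larger of the two. For small $\gamma$ this means
\begin{equation}\label{eq:conj}
L_\gamma=L_\gamma^{(1)}.
\end{equation}

On the line, the corresponding conjecture was proved for $\gamma\geq3/2$ in~\cite{LieThi-76,AizLie-78}, and at the endpoint $\gamma=1/2$ by Hundertmark, Lieb and Thomas~\cite{HunLieTho-98}. The recent preprints~\cite{OpenAI-26a,OpenAI-26b} cover the exponents in between, including for matrix potentials.

Much less is known in the plane. Laptev and Weidl~\cite{LapWei-00} proved that $L_\gamma=L_\gamma^{\rm cl}$ for $\gamma\geq3/2$. Frank, Gontier and Lewin~\cite{FraGonLew-21} showed that~\eqref{eq:conj} fails for $\gamma>1$. For $1/2\leq\gamma<3/2$, good upper bounds follow by lifting one-dimensional inequalities~\cite{HunLapWei-00,FraHunJexNam-21}. Lifting is not available for $\gamma<1/2$, where the one-dimensional inequality is false.

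This paper concerns the limit $\gamma\to0$. An arbitrarily weak well has a bound state in two dimensions~\cite{Simon-76}, so $L_\gamma$ diverges in this limit. To our knowledge, the leading coefficient of the divergence has not been determined. The available methods~\cite{LieThi-76,Lieb-80,FraLieSei-10,HunKunRieVug-23} bound the number of eigenvalues below $-E$ by the integral of a function of $V(x)$ and $E$, and one then integrates over $E$. No argument of this form can give a constant smaller than $(1-o(1))/(4\pi\gamma)$, as we show in Remark~\ref{rem:fixed}. This misses the conjectured value by a factor $e$.

We close this gap by proving that
$$
\lim_{\gamma\to0}\frac{L_\gamma}{L^{(1)}_\gamma}=1,\qquad \lim_{\gamma\to0}\gamma L_\gamma=\frac1{4\pi e}.
$$
The proof treats all energies together, through a two-dimensional counterpart of the monotonicity lemma of~\cite{HunLieTho-98}. It also applies at the endpoint $\gamma=0$, where the power $E^\gamma$ has to be replaced by $1/|\log E|$ for small $E$.

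\section{Main Results}

For $0\leq V\in L^1_{\rm loc}(\R^2)$ we define the numbers $E_j\geq0$ by the min-max formula
\begin{equation}\label{eq:minmax}
E_j:=\sup_{\substack{S\subset C_c^\infty(\R^2)\\ \dim S=j}}\ \min_{\substack{u\in S\\ \|u\|_2=1}}\left(\int_{\R^2}V|u|^2-\int_{\R^2}|\nabla u|^2\right)_+.
\end{equation}
When $V\in L^{1+\gamma}(\R^2)$, these are the absolute values of the negative eigenvalues, repeated according to multiplicity and completed by zeros. We write $\log_+=\max(\log,0)$, and
\begin{equation}\label{eq:K0}
K_0(z)=\frac12\int_0^\infty e^{-t-z^2/(4t)}\,\frac{dt}{t},\qquad z>0,
\end{equation}
is the modified Bessel function.

\begin{theorem}[\textbf{The Lieb--Thirring constant for small exponents}]\label{thm:main}\mbox{}\\
\underline{\emph{(1, explicit upper bound)}} For every $\gamma>0$,
\begin{equation}\label{eq:upper}
L_\gamma\leq\frac1{2\pi}\left(\frac{\log2}{4}\right)^{\gamma}\frac{(1+\gamma)^{2+2\gamma}}{\gamma^{2\gamma}}\ \sup_{z>0}z^{2\gamma}K_0(z).
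\end{equation}

\medskip

\noindent\underline{\emph{(2, sharp asymptotics)}} For $0<\gamma\leq1/2$,
\begin{equation}\label{eq:two sided}
\frac{(4\gamma)^{-\gamma}}{(1+\gamma/2)^{1+\gamma}}\leq4\pi e\gamma\,L^{(1)}_\gamma\leq4\pi e\gamma\,L_\gamma\leq\frac{(2\log2)^\gamma(1+\gamma)^{2+2\gamma}}{\gamma^{2\gamma}}.
\end{equation}
In particular, as $\gamma\to0$,
\begin{equation}\label{eq:asymp}
L_\gamma=\frac{1+O(\gamma|\log\gamma|)}{4\pi e\gamma}
\qquad\text{and}\qquad
\frac{L_\gamma}{L_\gamma^{(1)}}=1+O(\gamma|\log\gamma|).
\end{equation}
\end{theorem}

We add three remarks.

\medskip

\noindent\textbf{1.} The theorem establishes the conjecture~\eqref{eq:conj} in the limit $\gamma\to0$. We do not prove the equality~\eqref{eq:conj} for any fixed $\gamma>0$.

\medskip

\noindent\textbf{2.} Two ingredients of the proof come from earlier work. We split the Birman--Schwinger operator at a frequency depending on the value $V(x)$, which is Cwikel's idea~\cite{Cwikel-77}. Our smooth splitting is close to that of~\cite{HunKunRieVug-23}. We then sum eigenvalues taken at different energies, using the monotonicity of their partial sums. This scheme is due to Hundertmark, Lieb and Thomas~\cite{HunLieTho-98}, see also~\cite{HunLapWei-00}.

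\medskip

\noindent\textbf{3.} The scheme of~\cite{HunLieTho-98} needs a Green function that is finite on the diagonal. The planar one, $(2\pi)^{-1}K_0(\sqrt E\,|x-y|)$, is not. The new point is that the regularization
$$
K_0\left(\sqrt E\,\sqrt{|x-y|^2+a(x)+a(y)}\right),
$$
once normalized to equal $1$ on the diagonal, has the required monotonicity in $E$ for \emph{every} positive function $a$. We may therefore take $a$ proportional to $1/V$, which makes the two ingredients compatible.

\bigskip

Inequality~\eqref{eq:LT} is false at $\gamma=0$. The same method gives the following substitute.

\begin{theorem}[\textbf{The endpoint case}]\label{thm:end}\mbox{}\\
(1) For every $0<\delta<1$ and every $0\leq V\in L^1_{\rm loc}(\R^2)$,
\begin{equation}\label{eq:log}
\sum_{j:\,E_j>0}\frac1{\log(e+1/E_j)}\leq\frac1{4\pi(1-\delta)^2}\int_{\R^2}V\left(1+\log_+\frac V{\delta^2}\right).
\end{equation}

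\medskip

\noindent(2) Let $A>0$. There are constants $B,v_0>0$ such that
\begin{equation}\label{eq:log gen}
\sum_{j:\,E_j>0}\frac1{\log(e+1/E_j)}\leq A\int_{\R^2}V+B\int_{\R^2}V\log_+\frac V{v_0}
\end{equation}
for all such $V$ if and only if $A>1/(4\pi)$.
\end{theorem}

This relates to earlier work as follows.

\medskip

\noindent\textbf{1.} Kova\v{r}\'{\i}k, Vugalter and Weidl~\cite{KovVugWei-07} bounded an equivalent sum by norms of $V$ that refer to a chosen origin, without optimal constants. The right side of~\eqref{eq:log} is translation invariant.

\medskip

\noindent\textbf{2.} On the line, the endpoint inequality $\sum_j\sqrt{E_j}\leq\frac12\int V$ of~\cite{HunLieTho-98} holds with the constant of a single weakly coupled state. In the plane that constant is $1/(4\pi)$, by~\cite{Simon-76}. It is again the threshold, but a next-order term makes the inequality fail at the threshold itself.

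\bigskip

Section~\ref{sec:model} introduces the regularized operators and proves their monotonicity. In Section~\ref{sec:main} we compare them with the Birman--Schwinger operator and obtain Theorem~\ref{thm:main}. Theorem~\ref{thm:end} is proved in Section~\ref{sec:end}.

\section{The regularized model}\label{sec:model}

In this section $\Omega\subset\R^2$ is a set of positive measure, $a:\Omega\to(0,\infty)$ is measurable, and $m:\Omega\to(0,\infty)$ is integrable. We set
$$
R(x,y):=\sqrt{|x-y|^2+a(x)+a(y)}.
$$
For $E>0$, let $T_E$ be the operator on $L^2(\Omega)$ with kernel $\sqrt{m(x)}\,C_E(x,y)\sqrt{m(y)}$, where
\begin{equation}\label{eq:C}
C_E(x,y):=\frac{K_0(\sqrt E\,R(x,y))}{K_0(\sqrt E\,R(x,x))^{1/2}\,K_0(\sqrt E\,R(y,y))^{1/2}}.
\end{equation}

We first check that $T_E$ is non-negative and compute its trace. Let $p_s(x)=(4\pi s)^{-1}e^{-|x|^2/(4s)}$ be the heat kernel, and let $\cH=L^2((0,\infty)\times\R^2)$. For $x\in\Omega$ define $\xi^E_x\in\cH$ by
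$$
\xi^E_x(s,z):=e^{-Es/2}\,e^{-a(x)/(4s)}\,p_{s/2}(z-x).
$$
The semigroup property and~\eqref{eq:K0} give
\begin{equation}\label{eq:Gram}
\langle\xi^E_x,\xi^E_y\rangle_{\cH}=\int_0^\infty e^{-Es-R(x,y)^2/(4s)}\frac{ds}{4\pi s}=\frac1{2\pi}K_0\big(\sqrt E\,R(x,y)\big).
\end{equation}
Thus $C_E$ is the Gram kernel of the unit vectors $\xi^E_x/\|\xi^E_x\|$. In particular $0<C_E\leq1$, and $T_E=J_E^*J_E$ with
\begin{equation}\label{eq:J}
J_Ef:=\int_\Omega\sqrt{m(x)}\,f(x)\frac{\xi^E_x}{\|\xi^E_x\|}\,dx.
\end{equation}
The operator $J_E$ is Hilbert--Schmidt, with squared norm $\int_\Omega m$. Hence
\begin{equation}\label{eq:trace}
T_E\geq0,\qquad\tr T_E=\int_\Omega m\qquad\text{for all }E>0.
\end{equation}
We denote the eigenvalues of $T_E$ by $\lambda_1(E)\geq\lambda_2(E)\geq\dots\geq0$.

The dependence on $E$ is controlled by a classical formula for Brownian hitting times, see for instance~\cite{Kent-78}. We include its short proof.

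\begin{lemma}[\textbf{Ratios of Bessel functions}]\label{lem:Bessel}\mbox{}\\
For $0<E<E'$ there is a probability measure $\nu$ on $(0,\infty)$ such that
\begin{equation}\label{eq:ratio}
\frac{K_0(\sqrt{E'}\,r)}{K_0(\sqrt E\,r)}=\int_0^\infty e^{-tr^2}\,d\nu(t)\qquad\text{for all }r>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a standard planar Brownian motion with $|W_0|=\sqrt{E'}$. Let $\tau$ be the first time at which $|W_t|=\sqrt E$. By continuity and recurrence, $0<\tau<\infty$ almost surely.

The function $w(z)=K_0(r|z|)$ solves $\Delta w=r^2w$ for $z\neq0$, and it is bounded on $\{|z|\geq\sqrt E\}$. By It\^o's formula, $e^{-r^2(t\wedge\tau)/2}w(W_{t\wedge\tau})$ is a bounded martingale. Taking expectations and letting $t\to\infty$ gives
$$
K_0(\sqrt{E'}\,r)=K_0(\sqrt E\,r)\,\mathbb E\big[e^{-r^2\tau/2}\big].
$$
We take $\nu$ to be the law of $\tau/2$, which does not depend on $r$.
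\end{proof}

Since $r^2$ enters the exponent in~\eqref{eq:ratio} linearly, the terms $a(x)$ and $a(y)$ factor out when $r=R(x,y)$. This is the reason for our choice of regularization.

\begin{lemma}[\textbf{Monotonicity of partial sums}]\label{lem:mono}\mbox{}\\
For every $n\geq1$, the function
$$
S_n(E):=\lambda_1(E)+\dots+\lambda_n(E)
$$
is non-increasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Fix $0<E<E'$ and let $\nu$ be given by Lemma~\ref{lem:Bessel}. On the set of pairs $\omega=(t,k)\in(0,\infty)\times\R^2$, consider the probability measure $dP(\omega)=p_t(k)\,dk\,d\nu(t)$. Define
$$
g_\omega(x):=e^{ik\cdot x}\,e^{-ta(x)}\left(\int_0^\infty e^{-2t'a(x)}\,d\nu(t')\right)^{-1/2}.
$$
Then
\begin{equation}\label{eq:unit}
\int|g_\omega(x)|^2\,dP(\omega)=1\qquad\text{for all }x\in\Omega.
\end{equation}
We have $\int e^{ik\cdot(y-x)}p_t(k)\,dk=e^{-t|x-y|^2}$. Applying~\eqref{eq:ratio} to each of the three Bessel functions in~\eqref{eq:C}, we therefore find
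$$
C_{E'}(x,y)=C_E(x,y)\int\overline{g_\omega(x)}\,g_\omega(y)\,dP(\omega).
$$

Let $f\in L^2(\Omega)$. By~\eqref{eq:unit} we have $\int\|g_\omega f\|_2^2\,dP=\|f\|_2^2$, so $g_\omega f\in L^2(\Omega)$ for almost every $\omega$. Moreover
\begin{equation}\label{eq:average}
\langle f,T_{E'}f\rangle=\int\langle g_\omega f,T_E\,g_\omega f\rangle\,dP(\omega).
\end{equation}
Here Fubini's theorem applies because $|C_E|\leq1$ and, by the Cauchy--Schwarz inequality,
$$
\int\left(\int_\Omega\sqrt m\,|g_\omega f|\right)^2dP(\omega)\leq\|f\|_2^2\int_\Omega m<\infty.
$$

Write $T_E=\sum_{l\geq1}\lambda_l(E)|\varphi_l\rangle\langle\varphi_l|$ with $(\varphi_l)$ orthonormal, and let $f_1,\dots,f_n$ be any orthonormal family in $L^2(\Omega)$. By~\eqref{eq:average},
$$
\sum_{i=1}^n\langle f_i,T_{E'}f_i\rangle=\sum_{l\geq1}\lambda_l(E)\,w_l,
\qquad
w_l:=\sum_{i=1}^n\int|\langle\varphi_l,g_\omega f_i\rangle|^2\,dP(\omega).
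$$
We use Bessel's inequality once in $i$ and once in $l$. Together with~\eqref{eq:unit}, this gives
$$
0\leq w_l\leq\int\|\overline{g_\omega}\,\varphi_l\|_2^2\,dP=1,
\qquad
\sum_{l\geq1}w_l\leq\sum_{i=1}^n\int\|g_\omega f_i\|_2^2\,dP=n.
$$
The $\lambda_l(E)$ are non-negative and non-increasing in $l$, so $\sum_l\lambda_l(E)w_l\leq S_n(E)$. Choosing $f_1,\dots,f_n$ to be the first $n$ eigenfunctions of $T_{E'}$ yields $S_n(E')\leq S_n(E)$.
\end{proof}

As in~\cite{HunLieTho-98}, monotonicity allows us to evaluate each eigenvalue at its own energy.

\begin{lemma}[\textbf{Summing over different energies}]\label{lem:sum}\mbox{}\\
For any numbers $E_1\geq E_2\geq\dots\geq E_n>0$,
$$
\sum_{j=1}^n\lambda_j(E_j)\leq\int_\Omega m.
$$
\end{lemma}

\begin{proof}
We show by induction that $\sum_{j\leq n}\lambda_j(E_j)\leq S_n(E_n)$. For $n=1$ this is an equality. For $n\geq2$, the induction hypothesis and Lemma~\ref{lem:mono} give
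$$
\sum_{j=1}^n\lambda_j(E_j)\leq S_{n-1}(E_{n-1})+\lambda_n(E_n)\leq S_{n-1}(E_n)+\lambda_n(E_n)=S_n(E_n).
$$
Finally $S_n(E_n)\leq\tr T_{E_n}=\int_\Omega m$ by~\eqref{eq:trace}.
\end{proof}

\section{Proof of the main bound}\label{sec:main}

We now return to $-\Delta-V$. The upper bounds in both theorems are special cases of the next statement.

\begin{lemma}[\textbf{A bound for general eigenvalue sums}]\label{lem:general}\mbox{}\\
Let $F:[0,\infty)\to[0,\infty)$ be continuous and non-decreasing, with $F(0)=0$ and $F>0$ on $(0,\infty)$. Set $F(\infty)=\sup F$. For $0<\delta<1$ and $v>0$, define
\begin{equation}\label{eq:Fstar}
F^*_\delta(v):=\sup_{E>0}F(E)\,K_0\left(\sqrt{\frac{4\delta^2E}{v\log2}}\right).
\end{equation}
Then every $0\leq V\in L^1_{\rm loc}(\R^2)$ satisfies
\begin{equation}\label{eq:general}
\sum_jF(E_j)\leq\frac1{2\pi(1-\delta)^2}\int_{\{V>0\}}V\,F_\delta^*(V).
\end{equation}
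\end{lemma}

\begin{proof}
We may assume that the right side is finite and that $V$ is not zero almost everywhere.

\medskip

\noindent\textbf{Step 1. Reduction and choice of the model.} Consider the truncations $\min(V,N)\one_{\{|x|\leq N\}}$. By~\eqref{eq:minmax} and monotone convergence, their numbers $E_j$ increase to those of $V$ as $N\to\infty$. Also $F_\delta^*$ is non-decreasing, because $K_0$ is decreasing. It is therefore enough to treat bounded potentials with compact support.

We apply Section~\ref{sec:model} with
\begin{equation}\label{eq:choice}
\Omega=\{V>0\},\qquad a(x)=\frac{2\delta^2}{V(x)\log2},\qquad m(x)=\frac1{2\pi}V(x)F_\delta^*(V(x)).
\end{equation}
Functions on $\Omega$ are extended by zero to $\R^2$.

\medskip

\noindent\textbf{Step 2. Removing the high frequencies.} For $E>0$, define $A_E,\widetilde A_E:L^2(\Omega)\to\cH$ by
\begin{align*}
(A_Ef)(s,\cdot)&:=e^{-Es/2}\,e^{s\Delta/2}\big(\sqrt V f\big),\\
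(\widetilde A_Ef)(s,\cdot)&:=e^{-Es/2}\,e^{s\Delta/2}\big(e^{-a/(4s)}\sqrt V f\big).
\end{align*}
Then $A_E^*A_E=\sqrt V(E-\Delta)^{-1}\sqrt V$ is the Birman--Schwinger operator, which is compact. Since the heat semigroup is a contraction on $L^2$,
$$
\|(A_E-\widetilde A_E)f\|_{\cH}^2\leq\int_\Omega V(x)|f(x)|^2\int_0^\infty\big(1-e^{-a(x)/(4s)}\big)^2\,ds\,dx.
$$
After the substitution $t=a(x)/(4s)$ and an integration by parts, the inner integral equals
$$
\frac{a(x)}4\int_0^\infty\frac{(1-e^{-t})^2}{t^2}\,dt=\frac{a(x)}2\int_0^\infty\frac{e^{-t}-e^{-2t}}{t}\,dt=\frac{a(x)\log2}{2}=\frac{\delta^2}{V(x)}.
$$
Hence
\begin{equation}\label{eq:high}
\|A_E-\widetilde A_E\|\leq\delta\qquad\text{for all }E>0.
\end{equation}

\medskip

\noindent\textbf{Step 3. Comparison with the model.} By definition,
$$
\widetilde A_Ef=\int_\Omega\sqrt{V(x)}\,f(x)\,\xi_x^E\,dx.
$$
In view of~\eqref{eq:J}, this means that
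\begin{equation}\label{eq:compare}
\sqrt{F(E)}\,\widetilde A_Ef=J_E(q_Ef),\qquad q_E(x):=\left(\frac{F(E)V(x)\|\xi_x^E\|^2}{m(x)}\right)^{1/2}.
\end{equation}
By~\eqref{eq:Gram}, $\|\xi_x^E\|^2=(2\pi)^{-1}K_0(\sqrt{2Ea(x)})$. The definitions~\eqref{eq:Fstar} and~\eqref{eq:choice} then give $0<q_E\leq1$ almost everywhere on $\Omega$.

Fix $j$ with $E_j>0$ and take $E=E_j$. The Birman--Schwinger principle (see~\cite{FraLapWei-22}) says that $A_E^*A_E$ has as many eigenvalues $\geq1$ as $-\Delta-V$ has eigenvalues $\leq-E$. So there is a subspace $X\subset L^2(\Omega)$ of dimension $j$ on which $\|A_Ef\|\geq\|f\|$. For $f\in X$, \eqref{eq:high} and~\eqref{eq:compare} give
\begin{align*}
\langle q_Ef,T_E\,q_Ef\rangle=F(E)\|\widetilde A_Ef\|^2&\geq(1-\delta)^2F(E)\|f\|^2\\
&\geq(1-\delta)^2F(E)\|q_Ef\|^2.
\end{align*}
Since $q_E>0$, the space $q_EX$ also has dimension $j$. By the min-max principle,
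$$
\lambda_j(E_j)\geq(1-\delta)^2F(E_j).
$$
We sum this over $j\leq n$ and apply Lemma~\ref{lem:sum}. This gives
$$
(1-\delta)^2\sum_{j=1}^nF(E_j)\leq\int_\Omega m
$$
for every $n$ with $E_n>0$, which proves~\eqref{eq:general}.
\end{proof}

To evaluate $F_\delta^*$ we use the bound
\begin{equation}\label{eq:K0 bound}
K_0(z)\leq\frac12\int_0^\infty\frac{e^{-t}\,dt}{t+z^2/4}\leq\frac12\int_0^1\frac{dt}{t+z^2/4}=\frac12\log\left(1+\frac4{z^2}\right).
\end{equation}
The first inequality follows from~\eqref{eq:K0} and $e^{-y}\leq(1+y)^{-1}$. The second holds because $e^{-t}$ is a probability density bounded by $1$, while $(t+z^2/4)^{-1}$ decreases in $t$.

All our lower bounds come from circular wells, tested with Moser's truncated logarithm~\cite{Moser-71}. The leading order of the resulting bound on $L_\gamma^{(1)}$ is well known in the language of Sobolev constants, compare~\cite{RenWei-94}.

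\begin{lemma}[\textbf{Weakly coupled wells}]\label{lem:trial}\mbox{}\\
For $v,t>0$, let $V$ equal $v$ on a disc and vanish outside it, with
$$
\int_{\R^2}V=\alpha_t:=\frac{2\pi}t+\frac{\pi}{2t^2}.
$$
Then $E_1\geq\pi v\,e^{-2t}/\alpha_t$.
\end{lemma}

\begin{proof}
Center the disc at the origin. Its radius $\ell$ satisfies $\pi\ell^2v=\alpha_t$. Put $r=\ell e^t$ and
$$
u(x)=\min\left\{1,\frac1t\log_+\frac r{|x|}\right\}.
$$
Then $u\in H^1(\R^2)$ and
$$
\int_{\R^2}Vu^2=\alpha_t,\qquad\int_{\R^2}|\nabla u|^2=\frac{2\pi}t,\qquad
\int_{\R^2}u^2\leq\frac1{t^2}\int_{|x|<r}\log^2\frac r{|x|}\,dx=\frac{\pi r^2}{2t^2}.
$$
The variational principle gives $E_1\geq r^{-2}=\pi v\,e^{-2t}/\alpha_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Item 1.} Take $F(E)=E^\gamma$ in Lemma~\ref{lem:general}. With $M_\gamma:=\sup_{z>0}z^{2\gamma}K_0(z)$, we have
$$
F_\delta^*(v)=\left(\frac{v\log2}{4\delta^2}\right)^\gamma M_\gamma,
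\qquad\text{so that}\qquad
L_\gamma\leq\frac{M_\gamma}{2\pi(1-\delta)^2}\left(\frac{\log2}{4\delta^2}\right)^\gamma.
$$
The choice $\delta=\gamma/(1+\gamma)$ gives~\eqref{eq:upper}.

\medskip

\noindent\textbf{Item 2.} Let $0<\gamma\leq1/2$. Setting $y=4/z^2$ in~\eqref{eq:K0 bound}, we get
$$
M_\gamma\leq\frac{4^\gamma}2\,\sup_{y>0}\,y^{-\gamma}\log(1+y).
$$
For $y\geq1$, we have
$$
y^{-\gamma}\log(1+y)\leq2^\gamma(2y)^{-\gamma}\log(2y)\leq\frac{2^\gamma}{e\gamma}.
$$
For $y\leq1$, we have $y^{-\gamma}\log(1+y)\leq1\leq2^\gamma/(e\gamma)$. The last inequality holds because $2^\gamma/\gamma$ decreases on $(0,1/2]$ and $2\sqrt2>e$. Thus $M_\gamma\leq8^\gamma/(2e\gamma)$. Inserting this in~\eqref{eq:upper} gives the upper bound in~\eqref{eq:two sided}.

For the lower bound, apply Lemma~\ref{lem:trial} with $v=1$ and $t=1/(2\gamma)$. Then $\int V^{1+\gamma}=\alpha_t=4\pi\gamma(1+\gamma/2)$, and
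$$
L_\gamma^{(1)}\geq\frac1{\alpha_t}\left(\frac{\pi e^{-2t}}{\alpha_t}\right)^\gamma=\frac1{4\pi e\gamma}\,\frac{(4\gamma)^{-\gamma}}{(1+\gamma/2)^{1+\gamma}}.
$$
This proves~\eqref{eq:two sided}. Both outer terms in~\eqref{eq:two sided} are $1+O(\gamma|\log\gamma|)$, and~\eqref{eq:asymp} follows.
\end{proof}

\begin{remark}[Counting at a fixed energy loses a factor $e$]\label{rem:fixed}\mbox{}\\
Suppose that a measurable function $\Phi\geq0$ with $\Phi(0,E)=0$ satisfies
$$
\#\{j:E_j\geq E\}\leq\int_{\R^2}\Phi(V(x),E)\,dx
$$
for all $V$ and all $E>0$. Integrating against $\gamma E^{\gamma-1}dE$ gives~\eqref{eq:LT} with a constant no smaller than $\gamma\int_0^\infty E^{\gamma-1}\Phi(1,E)\,dE$.

By Lemma~\ref{lem:trial} with $v=1$, we must have $\Phi(1,\pi e^{-2t}/\alpha_t)\geq1/\alpha_t$ for all $t>0$. Hence
$$
\Phi(1,E)\geq(1-o(1))\frac{\log(1/E)}{4\pi}\qquad\text{as }E\to0,
$$
where the $o(1)$ does not depend on $\Phi$. Since $\gamma\int_0^1E^{\gamma-1}\log(1/E)\,dE=1/\gamma$, the constant obtained in this way is at least $(1-o(1))/(4\pi\gamma)$ as $\gamma\to0$. This remains true if $\Phi$ is allowed to depend on $\gamma$.
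\end{remark}

\section{The endpoint case}\label{sec:end}

The logarithmic inequality follows from Lemma~\ref{lem:general} with a different choice of $F$. To see that the threshold value is not admissible, we keep one more term in the energy of a weak well.

\begin{proof}[Proof of Theorem~\ref{thm:end}]
\textbf{Item 1.} Take $F(E)=1/\log(e+1/E)$ for $E>0$, and $F(0)=0$. By~\eqref{eq:K0 bound} and $\log2<1$,
$$
2K_0\left(\sqrt{\frac{4\delta^2E}{v\log2}}\right)\leq\log\left(1+\frac v{\delta^2E}\right)\leq\log\left(1+\frac1E\right)+\log_+\frac v{\delta^2}.
$$
We have $F(E)\log(1+1/E)\leq1$ and $F(E)\leq1$, so
$$
F^*_\delta(v)\leq\frac12\left(1+\log_+\frac v{\delta^2}\right).
$$
Lemma~\ref{lem:general} now gives~\eqref{eq:log}.

\medskip

\noindent\textbf{Item 2.} If $A>1/(4\pi)$, choose $\delta\in(0,1)$ with $4\pi(1-\delta)^2A=1$. Then~\eqref{eq:log} is~\eqref{eq:log gen} with $B=A$ and $v_0=\delta^2$.

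Conversely, let $A\leq1/(4\pi)$ and let $B,v_0>0$ be arbitrary. Take the potential of Lemma~\ref{lem:trial} with $v=v_0$. The last integral in~\eqref{eq:log gen} vanishes, so the right side is at most $\alpha_t/(4\pi)$. As $t\to\infty$,
$$
\frac{4\pi}{\alpha_t}=2t+O(1),
$$
whereas
$$
\log\left(e+\frac1{E_1}\right)\leq\log\left(e+\frac{\alpha_te^{2t}}{\pi v_0}\right)=2t-\log t+O(1).
$$
For large $t$ we thus have $1/\log(e+1/E_1)>\alpha_t/(4\pi)$, and~\eqref{eq:log gen} fails.
\end{proof}

\end{document}
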